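# A wall-crossing invariant for knotted surfaces and exotic unknots without gauge theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an integer-valued invariant of closed surfaces in $S^4$ whose branched double-cover has $H_1=0$ and $b^+=1$. The invariant is defined from a tri-plane diagram, using only sheaf cohomology in Euclidean space. We prove that it satisfies wall-crossing, blow-up, and rational blow-down formulas. As an application, we show that it distinguishes infinitely many topologically unknotted surfaces of the same genus and normal Euler number.

## 1 Introduction

Odd Khovanov homology [ORS13] is defined from link diagrams, but much of its structure comes from branched double-covers. Migdail–Wehrli [MW26] recently showed that its reduced version is a module over $\Lambda^*H_1(\Sigma(L))$. They used this to prove that the odd invariant $n(F)$ of a ribbon 2-knot equals $|H_1(\Sigma(F))|$, a formula established for all 2-knots by Spyropoulos–Vidyarthi–Zhang [SVZ26]. The corresponding even invariant of a 2-knot is always trivial [Ras05, Tan06]. Thus these invariants of closed surfaces do not see the smooth structure, although Khovanov homology does distinguish exotic surfaces with boundary [HS24, LS22] and exotic compact 4-manifolds [RW24].

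Exotic closed surfaces in $S^4$ have been known since the work of Finashin–Kreck–Viro [FKV88]. Those examples, and the later ones in [Fin09, M+23, Miy23], were all detected by gauge theory.

In this paper, we construct a diagrammatic invariant that detects such surfaces. Call a closed surface $F\subset S^4$ *Lorentzian* if its branched double-cover $X=\Sigma(F)$ has $H_1(X)=0$ and $b^+(X)=1$. The classes of positive square in $H_2(X;\mathbb R)$ then form two *cones* $\pm\mathcal C$.

**Theorem 1.** *Let $F$ be Lorentzian, let $\mathcal C$ be a cone, and let $K\in H_2(X)$ be characteristic with $K^2>\sigma(X)$. The integer $w(F,K,\mathcal C)$ that Definition 13 assigns to a bridge trisection of $F$ is independent of the bridge trisection. It satisfies*
$$w(F,K,\mathcal C)+w(F,K,-\mathcal C)=1,\qquad w(F,-K,-\mathcal C)=w(F,K,\mathcal C).$$

The numbers $w(F,K,\mathcal C)$ and $-w(F,K,-\mathcal C)$ play the roles of the Seiberg–Witten invariants in the two chambers, and the first identity is the wall-crossing formula. The next theorem contains both the blow-up formula and the rational blow-down formula.

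**Theorem 2.** *Let $F$ and $F'$ agree outside a 4-ball $B$ whose boundary meets them in a two-bridge link or an unknot. Suppose that $F\cap B$ and $F'\cap B$ are ribbon surfaces with negative definite branched double-covers. Suppose also that the branched double-cover $X_1$ of the complement of $B$ has $H_1=0$ and $b^+=1$. If $K$ and $K'$ have the same restriction to $X_1$, and $\mathcal C$ and $\mathcal C'$ contain the same cone of $X_1$, then*
$$w(F,K,\mathcal C)=w(F',K',\mathcal C')$$
*whenever both sides are defined.*

Let $U_n$ be the standard connected sum of $n+1$ projective planes with $\Sigma(U_n)=\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2$, and let $h\in\mathcal C$ be the class of a line.

**Theorem 3.** *The invariant $w(U_n,K,\mathcal C)$ equals $1$ if $K\cdot h>0$, and $0$ otherwise.*

For odd coprime integers $p,q\ge3$, we will consider a surface $F_{p,q}$ obtained from a standard surface by two rational blow-downs. Let $F^r_{p,q}$ be its connected sum with $r$ standard projective planes with cover $\overline{\mathbb{CP}}{}^2$.

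**Theorem 4.** *Fix $r\ge1$. Every $F^r_{p,q}$ is topologically isotopic to $U_{9+r}$. The invariant $w$ distinguishes each of them smoothly from $U_{9+r}$, and it distinguishes infinitely many of them from one another.*

The existence of such families is known from gauge theory [Fin09, COP23]. The new results are Theorems 1 through 3, and the fact that a construction involving no differential equations detects these families. The very recent preprint [OAI26] announces exotic 4-spheres detected by Khovanov homology, and a companion preprint concerns knotted 2-spheres. We have not examined these preprints and do not use them.

The idea is to replace the action of first homology classes in [MW26] by an action by translations. To a tangle with $2g+2$ endpoints we assign a sheaf on $\mathbb R^g\times\mathbb R$. A half twist acts by an integral operator built from the piecewise linear interpolation of $s^2/2$ at the integers. Using $s^2/2$ itself gives a theory that knows only the homology of the branched double-cover. The smooth information is carried by the bounded difference between these two functions. We extract it by translating the three sheaves of a bridge trisection against each other.

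The sheaf formalism is due to Tamarkin [Tam08]. Braid actions by twist functors go back to work such as [KhS02], and link homology was applied to bridge trisections by Saltz [Sal18]. Our construction is also close in spirit to Némethi's lattice cohomology [Ném08], to Daemi's plane Floer homology [Dae15], and to the piecewise linear description of the Tate curve used by Lekili–Perutz [LP12]. The examples use the rational blow-down of Fintushel–Stern [FS97], in the equivariant form due to Finashin [Fin09].

**Conventions.** Surfaces are smooth and may be nonorientable. Coefficients are integers unless stated otherwise, and we identify $H_2$ and $H^2$ of a closed oriented 4-manifold. A form of rank zero counts as negative definite. Two-bridge links have nonzero determinant.

**Organization.** **Section 2** collects facts about bridge trisections and sheaves. **Section 3** constructs the braid group action. In **Section 4** we define the invariant and prove Theorem 1. Theorems 2 and 3 are proved in **Section 5**, and Theorem 4 in **Section 6**. **Section 7** comments on the relation to other theories.

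## 2 Preliminaries

### 2.1 Bridge Trisections

A *tangle* will mean an isotopy class of trivial tangles in a 3-ball, with $2g+2$ endpoints on a fixed axis in the boundary sphere. The braid group $B_{2g+2}$, with generators $\sigma_j$, acts transitively on tangles. A pair of tangles determines a link $T\cup\overline{T'}$.

A crossingless tangle $T$ has a *cup at $i$* if it joins the endpoints $i$ and $i+1$. In this case $\sigma_iT=T$. For $|i-j|=1$, the tangle $\sigma_i\sigma_jT$ is crossingless and is obtained by *sliding* the cup to $j$. Any two crossingless tangles are related by slides.

Let $T_\emptyset$ have cups at $1,3,\dots,2g+1$. For $J\subset\{1,\dots,g\}$, let $T_J$ be obtained from it by band surgery along the segments $(2j,2j+1)$ for $j\in J$. Put $T_*=T_{\{1,\dots,g\}}$. Let $T^+$ denote $T$ with an additional cup on the right.

A *bridge trisection* is described by a triple of tangles whose pairwise unions are unlinks. Capping these unlinks by trivial disks gives a surface in $S^4$. We will use the following results.

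* **(B1)** If $T\cup\overline{T'}$ is an unlink, then some braid takes $(T,T')$ to a pair $(T_\emptyset,T_J)$ [MZ17, Proposition 2.3].
* **(B2)** The stabilizer of $T_\emptyset$ is generated by $\sigma_1$, $\sigma_2\sigma_1^2\sigma_2$, and the $\sigma_{2i}\sigma_{2i-1}\sigma_{2i+1}\sigma_{2i}$ [Hil75].
* **(B3)** Pairs with isotopic links are related by simultaneous braids and by perturbations $(T,T')\leftrightarrow(T^+,\sigma_{2g+3}\sigma_{2g+2}T'^+)$ [Bir76].
* **(B4)** Every closed surface in $S^4$, connected or not, has a bridge trisection. Any two are related by simultaneous braids, stabilizations, and destabilizations [MZ17, Theorems 1.3 and 1.7].

A stabilization cuts a crossingless circle in one of the three link diagrams into two circles, along an arc that crosses the axis once and whose interior misses the diagram. It adds a cup to the third tangle at the two new endpoints. Geometrically, it is an isotopy supported in a ball that meets the surface in a trivial disk.

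We can simplify this move by braids. Flatten the link diagram onto the bridge sphere. The two new circles and the segment between the new endpoints cut the sphere into three disks. By (B1), the components in each disk can be made crossingless by a braid supported there. After a cyclic rotation of the endpoints, the move has the following form.

* **(S)** One of the new tangles is $T^+$. The other two are crossingless, and the last two endpoints lie on different circles of their union. The old triple consists of $T$ and the two tangles obtained by capping off these endpoints.

We also recall how bridge trisections arise from height functions [KSS82], [MZ17, Section 3]. Suppose that all minima of a surface lie below the equatorial $S^3$ and all maxima lie above it. The saddles can be represented by disjoint bands attached to the equatorial link. Shrink each band, and pull it to the bottom of the diagram together with its two attaching arcs. Then pull out the remaining minima and maxima of the link. This puts the link in the form $T\cup\overline{T_\emptyset}$, with each band on a segment $(2j,2j+1)$.

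If $J_-$ and $J_+$ index the lower and upper bands, then $(T,T_{J_-},T_{J_+})$ is a bridge trisection of the surface. Indeed, the trace of the bands is a union of disks in a 3-dimensional slice. By (B1), every bridge trisection arises in this way.

### 2.2 Homology of the Branched Double-Cover

Let $H_{\mathbb Z}$ be the first homology of the branched double-cover of the bridge sphere, and let $H=H_{\mathbb Z}\otimes\mathbb R$. The segments $(j,j+1)$ lift to generators $a_j$ with $\langle a_j,a_{j+1}\rangle=1$ and $a_1+a_3+\dots+a_{2g+1}=0$. We choose the handedness of $\sigma_j$ so that it acts by $a\mapsto a-\langle a_j,a\rangle a_j$.

A tangle lifts to a handlebody, and so determines a Lagrangian subgroup $L(T)\subset H_{\mathbb Z}$. We use the same symbol for its real span. Given three tangles, write $L_i=L(T_i)$. A *cycle* is a triple $y\in L_1\times L_2\times L_3$ with $y_1+y_2+y_3=0$. Capping each $y_i$ in its handlebody gives a 2-cycle.

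For a bridge trisection with branched double-cover $X$, we have $H_1(X)=H_{\mathbb Z}/(L_1+L_2+L_3)$. The group $H_2(X)$ is the group of cycles modulo those with a zero entry, and
$$y\cdot y'=\langle y_1,y_3'\rangle=-\langle y_1,y_2'\rangle .$$
See [FKSZ18, FM19]. The sign here fixes our orientation convention for $S^4$. If $k_{ij}$ and $k_{123}$ are the ranks of the intersections of the $L_i$, then computing the Euler characteristic gives
$$b_2(X)=g-k_{12}-k_{23}-k_{13}+2k_{123}.\tag{1}$$

### 2.3 Sheaves

Let $M$ be a finite-dimensional real vector space, and let $t$ be the last coordinate on $M\times\mathbb R$. For a closed set $N\subset M$ and a continuous function $f$ on $N$, let $E(f)_N$ be the constant sheaf $\mathbb Z$ on $\{x\in N,\ t\ge f(x)\}$. We omit $N$ when $N=M$.

Let $\otimes$ denote convolution in $t$ with proper supports, so that $E(f)\otimes E(f')=E(f+f')$. Tamarkin's category $\mathsf T(M)$ is the full subcategory of the bounded derived category on $M\times\mathbb R$ on which $E(0)$ acts as the unit. In it, tensoring with $E(f)$ is translation by $f$ in the $t$-direction. If $f\le f'$, there is a restriction map $E(f)\to E(f')$.

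We write $\int$ for the derived direct image with proper supports along a projection, and we suppress pullbacks. Base change, the projection formula, and Fubini's theorem hold. For a projection with fiber $\mathbb R^d$, the functor $\int[d]$ is left adjoint to pullback [KS90, Tam08].

There are three rules for integrating over a real variable $s$.

* **(I1)** If $f$ is convex in $s$ and tends to $+\infty$ as $|s|\to\infty$, then $\int E(f)\,ds=E(\min_sf)$.
* **(I2)** If $f$ is independent of $s$ over a closed set $N$, and is monotone and surjective in $s$ elsewhere, then $\int E(f)\,ds=E(f)_N[-1]$.
* **(I3)** $\int E(-s^2)\,ds=E(0)[-1]$.

They follow from base change, because a compact interval, a closed half-line, and a line have compactly supported cohomology $\mathbb Z$, $0$, and $\mathbb Z[-1]$.

For closed sets $A$ and $B$, one has $\operatorname{Hom}^*(\mathbb Z_A,\mathbb Z_B)=H^*(B,B\setminus A)$. If $N$ is a linear subspace, the Thom isomorphism therefore gives
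$$\operatorname{Hom}\bigl(E(f)_N,E(f')[j+\operatorname{codim}N]\bigr)=H^j(N,\{f>f'\}).\tag{2}$$

### 2.4 Bounded Errors

Let $P$ be a vector space of parameters. An *error* is a bounded continuous function $\varepsilon\colon P\to[0,\infty)$ with $\varepsilon(0)=0$. Let $\mathsf D(M\times P)$ have the same objects as $\mathsf T(M\times P)$, and morphisms
$$\operatorname{Hom}_{\mathsf D}(\mathcal F,\mathcal G)=\varinjlim_\varepsilon\operatorname{Hom}_{\mathsf T}(\mathcal F,E(\varepsilon)\otimes\mathcal G).$$
Thus $E(f)\cong E(f')$ in $\mathsf D$ whenever $|f-f'|$ is bounded by an error. Tensor products, integration over $M$, and linear changes of parameters all descend to $\mathsf D$.

For a subspace $N\subset P$, put
$$R^j(N,f)=\varinjlim_\varepsilon H^j(N,\{f>\varepsilon\}),\qquad R^j_\infty(N,f)=\varinjlim_{C\to\infty}H^j(N,\{f>C\}).$$
There is a natural map $R^j\to R^j_\infty$. By (2), $R^j(N,f)$ is the group of morphisms $E(f)_N\to E(0)[j+\operatorname{codim}N]$ in $\mathsf D(P)$. The only automorphisms of $E(f)_N$ are $\pm1$.

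**Lemma 5.**

*(a) The group $R^0(N,f)$ is $\mathbb Z$ if $f$ is bounded above by an error, and is zero otherwise.*

*(b) Let $p\mapsto K_p$ be an affine surjection from $N$ to a space with a nondegenerate form of positive index $b^+$, and let $f(p)=K_p^2/8+\mathrm{const}$. Then $R^*_\infty(N,f)$ is $\mathbb Z$, concentrated in degree $b^+$.*

*(c) If moreover $b^+=1$ and $f(0)>0$, then $R^1(N,f)$ is the group of integer triples $(s_0,s_{\mathcal C},s_{-\mathcal C})$ modulo constant triples. The map to $R^1_\infty$ is $s_{\mathcal C}-s_{-\mathcal C}$.*

*Proof.* Part (a) holds because $N$ is connected. For (b), the set $\{f>C\}$ is homotopy equivalent to $S^{b^+-1}$ for large $C$.

In (c), the sets $\{f>\varepsilon\}$ are cofinal with the unions of a small ball about $0$ and a set $\{f>C\}$. Such a union has three components: the ball, and one end in each cone. The relative $H^1$ is the reduced $H^0$ of this union. ∎

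## 3 A Braid Group Action on Sheaves

### 3.1 Translations and Twists

Let $V=\mathbb R^g$, and let $\mathfrak h$ be the space of affine functions on $T^*V=\{(x,\xi)\}$. Write an element of $\mathfrak h$ as $v=\lambda(x)-\xi(\theta)$, with $\lambda$ affine and $\theta\in V$. Let $e^v$ be the pushforward under the time-one flow of the vector field $\theta\cdot\partial_x+\lambda\partial_t$ on $V\times\mathbb R$. Then
$$e^ve^{v'}=e^{v+v'+\langle v,v'\rangle/2},\qquad \langle v,v'\rangle=d\lambda(\theta')-d\lambda'(\theta).$$
We allow $v$ to depend on parameters. Define
$$\ell_{2i}=-\xi_i,\qquad \ell_{2i-1}=x_i-x_{i-1},\qquad\text{where } x_0=0,\quad x_{g+1}=\tfrac{g+1}2 .$$
Sending $a_j$ to the linear part of $\ell_j$ identifies $H$ with the linear functions on $T^*V$, compatibly with the pairings. We also regard $v\in H$ as the vector $(\theta,d\lambda)\in T^*V$, so that $a(v)=\langle a,v\rangle$.

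Let $\chi$ be the piecewise linear function that agrees with $s^2/2$ at the integers. We will use the elementary identities
$$\psi(s):=\chi(s)-\tfrac{s^2}2=\tfrac18-\tfrac12\operatorname{dist}\bigl(s,\mathbb Z+\tfrac12\bigr)^2,$$
$$\varphi(y):=-\min_s\bigl(\chi(s)+sy\bigr)=\tfrac{y^2}2-\tfrac12\operatorname{dist}(y,\mathbb Z)^2.$$
Both $\chi$ and $\varphi$ are convex. For $\ell\in\mathfrak h$, define the *twist* and the *quadratic twist* by
$$\tau_\ell\mathcal F=\int E(\chi(s))\otimes e^{s\ell}\mathcal F\,ds,\qquad \bar\tau_\ell\mathcal F=\int E(s^2/2)\otimes e^{s\ell}\mathcal F\,ds .$$
Also let $\sigma_\ell(v)=v-\langle\ell,v\rangle\ell$.

**Lemma 6.**

*(a) The functor $\tau_\ell$ is an autoequivalence of $\mathsf T(V\times P)$.*

*(b) The functors $\tau_j=\tau_{\ell_j}$ satisfy the braid relations.*

*(c) For a linear map $v\colon P\to\mathfrak h$, we have $\tau_\ell e^v\cong e^{\sigma_\ell v}\tau_\ell$ in $\mathsf D(V\times P)$. The same holds in $\mathsf T$ for a fixed $v$ with $\langle\ell,v\rangle\in\mathbb Z$.*

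*All three statements also hold for quadratic twists, and then (c) holds in $\mathsf T$ for every $v$.*

*Proof.* (a) Define $\tau'_\ell$ using $E(-\chi)[1]$ in place of $E(\chi)$. In either composite with $\tau_\ell$, the coefficient of $e^{x\ell}$ is $\int E(\chi(s-x)-\chi(s))\,ds\,[1]$. The function here is monotone in $s$ by convexity, and differs from $-sx$ by a bounded function of $s$. By (I2), the coefficient is $E(0)_{\{x=0\}}$.

(b) Twists commute when $\langle\ell,\ell'\rangle=0$. If $\langle\ell,\ell'\rangle=\pm1$, then (I1) gives $\tau_\ell\tau_{\ell'}\tau_\ell=\iint E(\Phi(x,y))\otimes e^{x\ell+y\ell'}dx\,dy$, where
$$\Phi(x,y)=\chi(y)+\min_{s+s'=x}\Bigl(\chi(s)+\chi(s')+\tfrac12y(s-s')\Bigr).$$
We must show that $\Phi$ is symmetric. It is even in each variable, and
$$\Phi(x,y)-\tfrac14(x^2+y^2)=\psi(y)+\min_{s+s'=x}\Bigl(\psi(s)+\psi(s')+\tfrac14(s-s'+y)^2\Bigr)$$
is invariant under translation by $(1,\pm1)$. By continuity, it therefore suffices to take $0<x,y<1$. The convex function of $s$ in the definition of $\Phi$ then has slope $y-1$ just left of $0$, and slope $y$ just right of $0$. So its minimum is at $s=0$, and $\Phi=(x+y-xy)/2$.

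(c) Put $n=\langle\ell,v\rangle$. Then $e^{s\ell}e^v=E(sn+n^2/2)\otimes e^{\sigma_\ell v}e^{(s+n)\ell}$, and
$$\chi(s)+sn+n^2/2=\chi(s+n)+\psi(s)-\psi(s+n).$$
The last difference vanishes for $n\in\mathbb Z$, and is bounded by the error $\min(|n|,1)$.

For quadratic twists, use the same formulas with $\psi=0$. ∎

For a braid $\beta$, we write $\beta$ and $\bar\beta$ for the two resulting functors. The next lemma shows that near a cup they differ only by a constant.

**Lemma 7.** *Suppose that $e^{s\ell}\mathcal F\cong E(s\rho)\otimes\mathcal F$ as a family in $s$, where $\rho\in\mathbb Z+\frac12$. If $\langle\ell,\ell'\rangle=\eta=\pm1$, then*
$$\tau_\ell\mathcal F\cong E\bigl(\tfrac18-\tfrac{\rho^2}2\bigr)\otimes\mathcal F,\qquad \tau_\ell\tau_{\ell'}\mathcal F\cong\int E\bigl(\tfrac18-\tfrac{\rho^2}2-\eta\rho r\bigr)\otimes e^{r\ell'}\mathcal F\,dr .$$
*The same formulas hold for quadratic twists, without the term $\frac18$.*

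*Proof.* The first formula follows from (I1) and $\varphi(\rho)=\rho^2/2-1/8$. For the second, note that $e^{s\ell}e^{r\ell'}\mathcal F\cong E(s(\rho+\eta r))\otimes e^{r\ell'}\mathcal F$. Integrating over $s$ leaves the function $\chi(r)-\varphi(\rho+\eta r)$. Since $\varphi(\rho+\eta r)=(\rho+\eta r)^2/2+\psi(r)-1/8$, the two copies of $\psi$ cancel. ∎

### 3.2 The Sheaf of a Marked Tangle

A *Gaussian* is an object $G=E(Q)_W[n]$, where $W$ is a nonempty affine subspace and $Q$ is a polynomial of degree at most two. It determines the affine Lagrangian
$$\Lambda(G)=\{(x,\xi): x\in W,\ \xi|_{TW}=dQ_x\}.$$
Conversely, $\Lambda(G)$ determines $G$ up to a *shift*, meaning a tensor product with $E(c)[m]$ for constants $c$ and $m$. The functor $e^v$ translates $\Lambda(G)$ by the linear part of $v$.

By (I1)–(I3), an integral of a Gaussian is a Gaussian or zero. It is supported where $Q$ has a fiberwise critical point, and its polynomial is the critical value. In particular, quadratic twists preserve Gaussians.

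The functions vanishing on $\Lambda(G)$ are exactly those whose flows preserve $G$. By Lemma 6(c), $\bar\tau_\ell$ transforms this space of functions by $\sigma_\ell$.

Let $\mathfrak q\colon H_{\mathbb Z}\to\mathbb Z/2$ be the quadratic refinement of $\langle\ ,\ \rangle$ with $\mathfrak q(a_j)=1$ for $j\le2g$. A *marking* of $T$ is an affine Lagrangian $\Lambda$ parallel to $L(T)$ such that, for every integral $a\in L(T)$, the constant
$$\kappa(a):=2a|_\Lambda$$
is an integer congruent to $\mathfrak q(a)$. The markings of $T$ form one orbit under translation by $H_{\mathbb Z}$.

Braids take markings to markings. To see this, let $\Pi=\{a+c: a\in H_{\mathbb Z},\ 2c\in\mathfrak q(a)+2\mathbb Z\}\subset\mathfrak h$. The marking condition says that members of $\Pi$ which are constant on $\Lambda$ are integers there. Our choice of $x_{g+1}$ ensures that $\ell_j+\frac12\in\Pi$ for every $j$. Hence $\sigma_{\ell_j}$ preserves $\Pi$.

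The markings of $T_*$ are the graphs of $d\lambda$, where $\lambda$ is linear with coefficients in $\mathbb Z+\frac12$. Given a marked tangle $(T,\Lambda)$, choose $\beta$ with $\beta T_*=T$, and let $\lambda$ satisfy $\Lambda(\bar\beta E(\lambda))=\Lambda$. Put
$$A=\beta E(\lambda),\qquad \bar A=\bar\beta E(\lambda),$$
and let $\omega$ be the exponent sum of $\beta$.

**Lemma 8.** *If $T$ is crossingless, then $\bar A=E(Q)_W[n]$ with $Q$ affine, and*
$$A\cong E\bigl(\tfrac18(\omega+g-\dim W+2n)\bigr)\otimes\bar A.\tag{3}$$
*For arbitrary $T$, the objects $A$ and $\bar A$ depend only on $(T,\Lambda)$, up to shifts with the same homological degree.*

*Proof.* Suppose that $\beta T_*$ is crossingless with a cup at $i$. Then $\ell_i$ has a constant value in $\mathbb Z+\frac12$ on $\Lambda$, so Lemma 7 applies to $\bar A$. Consider the steps $\beta\mapsto\sigma_i\beta$ and $\beta\mapsto\sigma_i\sigma_j\beta$, where $|i-j|=1$.

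The first step changes $Q$ only by a constant. In the second step there are two cases.

* If $j$ is odd, then $W$ is parallel to the direction $\theta$ of $\ell_i$, so $\ell_j$ is nonconstant on $W$. By (I2), the integral in Lemma 7 lowers both $\dim W$ and $n$ by one.
* If $j$ is even, then $\ell_i$ is constant on $W$, so the direction of $\ell_j$ is not tangent to $W$. The integral raises $\dim W$ by one and preserves $n$.

In both cases $\dim W-2n$ increases by one, and an affine $Q$ stays affine. Whether $Q$ is affine depends only on $L(T)$, so it is affine for all crossingless tangles.

Each step increases $\omega+g-\dim W+2n$ by one. By Lemmas 6(a) and 7, equation (3) holds before a step if and only if it holds after the step. It holds for $\beta=1$. Slides connect every crossingless tangle to $T_\emptyset$, and the generators in (B2) are products of steps. This proves (3).

If $\beta$ and $\beta'$ are two choices for a general $T$, apply (3) to $\beta^{-1}\beta'$. This gives the last assertion. ∎

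By Lemma 6(c), translating the marking by $v\in H_{\mathbb Z}$ replaces $A$ and $\bar A$ by $e^vA$ and $e^v\bar A$, up to shifts.

We also need the effect of adding a cup. Write $z$ for the new variable $x_{g+1}$, and put $z_0=(g+1)/2$. Extension by zero from the hyperplane $z=z_0$ commutes with $\tau_1,\dots,\tau_{2g+1}$. It takes $E(\lambda)$ to a Gaussian of a marking of $T_*^+$. Hence Lemmas 7 and 8 show that, up to shifts and lattice translations,
$$A(T^+)=A(T)\boxtimes E(0)_{\{z_0\}},\qquad A(\sigma_{2g+3}\sigma_{2g+2}T^+)=A(T)\boxtimes E(z/2).\tag{4}$$
The same holds for $\bar A$.

### 3.3 Pairings

Consider families $\mathbf A=e^vA$ and $\mathbf A'=e^{v'}A'$, where $v,v'\colon P\to\mathfrak h$ are linear. There is an object $I(\mathbf A,\mathbf A')\in\mathsf T(P)$ with a natural isomorphism
$$\operatorname{Hom}(\mathbf A,\mathbf A'\otimes\mathcal G)=\operatorname{Hom}(I(\mathbf A,\mathbf A'),\mathcal G)\qquad\text{for }\mathcal G\in\mathsf T(P).\tag{5}$$
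Indeed, $\mathbf A'=\Psi E(0)$ for a composite $\Psi$ of twists and translations, and we can take $I=\int_V\Psi^{-1}\mathbf A\,[g]$.

This formula shows that $I$ commutes with changes of parameters and with external products. Equation (5) also holds in $\mathsf D$. By the Yoneda lemma, $I$ is unchanged when the same twist or translation is applied to both arguments.

For Gaussians $\bar A=E(Q)_W[n]$ and $\bar A'=E(Q')_{W'}[n']$, adjunction along $W'$ gives
$$I(e^v\bar A,e^{v'}\bar A')=\int_{W_p\cap W'_p}E(Q_p-Q'_p)\,[n-n'+\dim W']=E(c)_N[m].\tag{6}$$
Here the subscript $p$ denotes the translated data, and we assume that $\Lambda\cap\Lambda'\neq\emptyset$. The subspace $N\subset P$ is the locus where $\Lambda_p$ meets $\Lambda'_p$. The function $c(p)$ is the value of $Q_p-Q'_p$ at a common point.

**Definition 9.** A pair of tangles is *simple* if, for all markings with $\Lambda\cap\Lambda'\ne\emptyset$, there is a constant $\delta$ such that
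$$I(e^vA,e^{v'}A')\cong E(c+\delta)_N[m]\quad\text{in }\mathsf D(P).$$
Here $P=\mathfrak h\times\mathfrak h$ is the space of all $(v,v')$, and $c,N,m$ are as in (6).

**Lemma 10.** *If $T\cup\overline{T'}$ is an unlink, or the split union of a two-bridge link and a possibly empty unlink, then $(T,T')$ is simple. For an unlink,*
$$8\delta=\omega-\omega'+2m-g+k,\qquad k=\dim\bigl(L(T)\cap L(T')\bigr).\tag{7}$$

*Proof.* By Lemma 6, both assertions are invariant under simultaneous braids. For an unlink, we may therefore assume that both tangles are crossingless. Then Lemma 8 shows that the pair is simple. Since $Q$ and $Q'$ are affine,
$$m=n-n'+\dim W'-\dim(W\cap W'),\qquad g-k=\dim W+\dim W'-2\dim(W\cap W').$$
Together with (3), these give (7).

Next let $g=1$ and $T\ne T'$. By the classification of rational tangles, we may assume that $T'=T_*$ and $T=\beta\sigma_1^{-1}T_*$, where $\beta$ is a product of copies of $\sigma_1^{-1}$ and $\sigma_2$. For convex $f$, we have
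$$\tau_1^{-1}E(f)=E(f+\varphi),\qquad \tau_2E(f)=E\bigl(\min_s(\chi(s)+f(x-s))\bigr).$$
Thus $A=E(f)$ with $f$ convex, and $\bar A=E(\bar f)$ with $\bar f$ a strictly convex quadratic polynomial. The difference $f-\bar f$ is bounded. By (I1), the two pairings are given by minima whose difference is a bounded continuous function on $P$. Such a function differs from its value at $0$ by at most an error, so the pair is simple.

Finally, by (4), adding a split unknot or performing a perturbation multiplies both pairings by the same pairing of one-variable Gaussians. So both operations preserve simplicity. For a perturbation, the extra factor is invertible, so the converse also holds. Now apply (B3). ∎

## 4 The Invariant

### 4.1 Marked Triples

A *marked triple* consists of three marked tangles whose markings meet pairwise. It defines a functional on cycles by
$$K(y)=\kappa_1(y_1)+\kappa_2(y_2)+\kappa_3(y_3).$$
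This vanishes on cycles with a zero entry. It is characteristic, because
$$K(y)\equiv\mathfrak q(y_1)+\mathfrak q(y_2)+\mathfrak q(y_1+y_2)\equiv y\cdot y\pmod 2.$$

**Lemma 11.** *Every characteristic functional that vanishes on cycles with a zero entry comes from a marked triple. If $L_1+L_2+L_3=H_{\mathbb Z}$, the markings are unique up to a simultaneous lattice translation.*

*Proof.* Choose any integral functionals $\kappa_i\equiv\mathfrak q$ on the $L_i$. Their sum differs from $K$ by an even functional on the cycles. The cycles form a direct summand of $\bigoplus L_i$, so we can correct the $\kappa_i$ by even functionals to obtain $K$. They then agree on the $L_i\cap L_j$, which means that the markings meet pairwise.

For two such choices, the halves of the differences descend to an integral functional on $L_1+L_2+L_3=H_{\mathbb Z}$. This functional has the form $\langle\,\cdot\,,v\rangle$ with $v\in H_{\mathbb Z}$. ∎

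Suppose that all three pairs in a marked triple are simple. Let $P\subset\mathfrak h^3$ consist of those $p=(v_1,v_2,v_3)$ for which the translate of $\Lambda_2$ meets the translates of $\Lambda_1$ and $\Lambda_3$. Let $N\subset P$ be the subspace on which the latter two also meet.

Put $\mathbf A_i=e^{v_i}A_i$ and $I_{ij}=I(\mathbf A_i,\mathbf A_j)$. The universal maps from (5) can be composed:
$$\mathbf A_1\longrightarrow\mathbf A_2\otimes I_{12}\longrightarrow\mathbf A_3\otimes I_{23}\otimes I_{12}.$$
The composite corresponds to a morphism
$$\Delta\colon I_{13}\longrightarrow I_{12}\otimes I_{23}.$$
These morphisms are coassociative, since composition is associative. By Definition 9 and (2), we may regard $\Delta$, up to sign, as an element of $R^j(N,\gamma)$, where
$$\gamma=(c_{13}-c_{12}-c_{23})+(\delta_{13}-\delta_{12}-\delta_{23}),\qquad j=m_{12}+m_{23}-m_{13}-\operatorname{codim}N .$$
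Shifts of the $A_i$ cancel in this construction.

For $p\in N$, the translated markings define a real functional $K_p$ on cycles, with $K_0=K$. If $y$ is a real cycle, translating $\Lambda_3$ by $y_2$ changes $K$ by the functional $a\mapsto 2a\cdot y$. We claim that
$$c_{13}-c_{12}-c_{23}=K_p^2/8 .\tag{8}$$
To see this, choose points $z_{ij}$ in the pairwise intersections of the translated markings. The sides
$$y_1=z_{13}-z_{12},\qquad y_2=z_{12}-z_{23},\qquad y_3=z_{23}-z_{13}$$
of their triangle form a real cycle. On each Lagrangian, $dQ=\xi\,dx$. So the left side of (8) is the integral of $\xi\,dx$ around the triangle, which is $\langle y_1,y_3\rangle/2=y^2/2$. For any cycle $a$, we have $K_p(a)=-2\langle a_3,y_2\rangle=-2a\cdot y$. Thus $K_p$ is dual to $-2y$, and (8) follows.

### 4.2 The Index and the Wall-Crossing Formula

**Proposition 12.** *For a marked bridge trisection with branched double-cover $X$, we have*
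$$j=b^+(X),\qquad \gamma(p)=\frac{K_p^2-\sigma(X)}8,$$
*and $\Delta$ maps to a generator of $R^j_\infty(N,\gamma)\cong\mathbb Z$.*

*Proof.* After applying a braid and a fixed translation to all three objects, we may assume that $A_2=E(0)$. Let $P_0\cong V$ be the subspace of $P$ that fixes $A_1$ and $A_2$ and translates $A_3$ by $\theta\in V$.

The subspace $N$ is the kernel of the map that takes $p$ to the linear part of $v_1-v_3$ modulo $L_1+L_3$. Under this map, both $P$ and $P_0$ have image $(L_1+L_2+L_3)/(L_1+L_3)$. Hence $P_0$ is transverse to $N$, and $\operatorname{codim}N=k_{13}-k_{123}$. Moreover, $N\cap P_0$ surjects onto $H^2(X;\mathbb R)$, as noted before (8). So we may compute the image of $\Delta$ in $R^*_\infty$ over $P_0$.

Use the coordinates $x$ and $x'=x-\theta$ on $V\times P_0$. The three families are $A_1(x)$, $E(0)$, and $A_3(x')$. The pairings $I_{12}$ and $I_{23}$ are constant over $P_0$, and $\mathcal J=I_{12}\otimes I_{23}$ is a shift of $E(0)$. First integrating over $x$ and then using (5), we obtain
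$$\begin{aligned}\operatorname{Hom}^*\bigl(A_1(x),A_3(x')\otimes\mathcal J\otimes E(C)\bigr)&=\operatorname{Hom}^*\bigl(A_2\otimes I_{12},A_3\otimes\mathcal J\otimes E(C)\bigr)\\&=\operatorname{Hom}^*\bigl(\mathcal J,\mathcal J\otimes E(C)\bigr).\end{aligned}$$
The three groups are computed over $V\times P_0$, $V$, and a point. For $C\ge0$, the last group is $\mathbb Z$, generated by the restriction map. The two identifications are given by composition with the universal maps, so this generator corresponds to $\Delta$. Therefore $\Delta$ generates $R^*_\infty$. By (8) and Lemma 5(b), $j=b^+$.

Now add the three instances of (7). The exponent sums cancel, and (1) gives
$$8(\delta_{13}-\delta_{12}-\delta_{23})=-2j-2(k_{13}-k_{123})+g+k_{13}-k_{12}-k_{23}=b_2-2b^+=-\sigma(X).$$
Together with (8), this proves the formula for $\gamma$. ∎

**Definition 13.** Let $F$ be Lorentzian, and let $K$ be characteristic with $K^2>\sigma(X)$. Choose a bridge trisection, and mark it so that it represents $K$. By Proposition 12 and Lemma 5(c), $\Delta$ is a triple $(s_0,s_{\mathcal C},s_{-\mathcal C})$ with $s_{\mathcal C}-s_{-\mathcal C}=\pm1$. Define
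$$w(F,K,\mathcal C)=\frac{s_0-s_{-\mathcal C}}{s_{\mathcal C}-s_{-\mathcal C}}\in\mathbb Z .$$

This is independent of the sign of $\Delta$. By Lemma 11, it is also independent of the marking.

### 4.3 Invariance

**Lemma 14.** *The function $w$ is preserved by each move in (B4), under the isomorphism of $H_2(X)$ induced by that move.*

*Proof.* For a braid, this follows from Lemma 6 and the Yoneda lemma.

Consider a stabilization of the form (S). After a lattice translation, the object of $T^+$ is $A\boxtimes E(0)_{\{z_0\}}$. By Lemma 8, the other two objects are Gaussians with affine $Q$. Call their supports $W$ and $W'$.

The last segment joins different components of an unlink, so its lift has infinite order in the first homology of the branched double-cover. Equivalently, it pairs nontrivially with the intersection of the two Lagrangians. Hence some vector $\theta$ tangent to $W\cap W'$ has $z$-coordinate $1$. The two affine functions have the same derivative $\rho$ along $\theta$, because the markings meet.

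Change coordinates by the shear that fixes $\{z=z_0\}$ and takes $\theta$ to $\partial_z$. Each of the two Gaussians becomes the external product of its restriction to $\{z=z_0\}$ with $E(\rho z)$. On Lagrangians, this restriction is symplectic reduction along the last segment, which is the effect of capping off. It also takes the members of the new $\Pi$ that pair trivially with $z$ onto the old $\Pi$. So the restrictions are the objects of markings of the two old tangles.

The new triple of objects is thus the product of the old triple with a triple of one-variable Gaussians, two of which coincide. Up to translation, the latter comes from a bridge trisection with $g=1$ and $b_2=0$. Its class is $\pm1\in R^0$ by Proposition 12. Since $I$ and $\Delta$ respect external products, the new $\Delta$ is the pullback of the old one, up to sign.

Finally, corresponding cycles agree outside the preimage of the ball that supports the stabilization. This preimage is a ball, so they are homologous. ∎

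Lemma 14 determines $w$ only up to self-diffeomorphisms of $(S^4,F)$. We remove this ambiguity by adding an auxiliary component to $F$.

*Proof of Theorem 1.* The first identity follows from Definition 13. The braid $(\sigma_1\cdots\sigma_{2g})^{2g+1}$ fixes every tangle and acts on $H$ by $-1$. Lemma 14 therefore gives the second identity.

The isometry group of $H_2(X)$ acts properly discontinuously on the classes of positive square. We can thus choose an integral class $y$ with trivial stabilizer. The covering involution $\iota$ acts by $-1$ on $H_2(X;\mathbb Q)$, and trivially on $H_2(X,X\setminus F;\mathbb Q)$. So a nonzero multiple of $y$ is represented by an oriented surface $Y$ that misses the branch locus.

Project $Y$ generically to $S^4\setminus F$. Resolve the double points and join the components by tubes, compatibly with the orientation of $Y\cup-\iota Y$. We obtain a connected embedded surface $S\subset S^4\setminus F$. Its preimage has an orientation reversed by $\iota$, unique up to sign, and it represents a nonzero multiple of $y$. By adding handles, we arrange that $S$ is not homeomorphic to a component of $F$.

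Every bridge trisection of $F$ extends to $F\sqcup S$ after an isotopy of $S$ in the complement of $F$. Indeed, present the trisection as in Section 2.1, with the minima and maxima of $F$ in small polar balls and its saddles on the equator. Push $S$ out of these balls. This is possible because the exterior of trivial disks is a boundary collar together with 3- and 4-handles. The usual rearrangement of critical points, applied only to $S$, moves its minima down, its maxima up, and its saddles to the equator. Its banded link can then be put in the position of Section 2.1 without moving that of $F$.

Given two bridge trisections of $F$, extend both in this way and connect the extensions by (B4). Deleting $S$ turns each move into a move of the same kind, or into no move. By Lemma 14, the two functions $w$ differ by the lift of a diffeomorphism that preserves $F$ and takes one copy of $S$ to the other. This lift sends $y$ to $\pm y$, so it acts on $H_2(X)$ by $\pm1$. The second identity now shows that the two functions agree. ∎

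## 5 Cutting Along Two-Bridge Links

### 5.1 The Replacement Formula

*Proof of Theorem 2.* Let $\mathcal L$ be the link in $\partial B$. Choose a height function for which $B$ is the upper hemisphere, so that the two ribbon surfaces have only saddles and maxima. Push the maxima of $F\setminus B$ across the equator along disjoint arcs. The equatorial link becomes the split union of $\mathcal L$ and an unlink.

Place the lower bands and both families of upper bands simultaneously as in Section 2.1. Put
$$T_1=T,\qquad T_2=T_{J_-},\qquad T_3=T_\emptyset,\qquad T_4=T_{J_+},$$
where $J_+$ indexes the bands of $F\cap B$. Then $(T_1,T_2,T_4)$ is a bridge trisection of $F$. The one for $F'$ differs only in $T_4$. All pairs among the four tangles are simple, by Lemma 10.

The cover of the lower hemisphere is $X_1$ with neighborhoods of arcs removed. It is built from its boundary by attaching 2-handles along the $a_{2j}$ for $j\in J_-$, and then 3- and 4-handles. Hence $L_1+L_2+L_3=H_{\mathbb Z}$, and the cycles of $(T_1,T_2,T_3)$ represent all of $H_2(X_1)$.

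The subgroup $L(T_J)$ is spanned by the $\xi_j$ for $j\in J$ and the $x_j$ for $j\notin J$. Since $J_-$ and $J_+$ are disjoint,
$$L_3=(L_2\cap L_3)+(L_3\cap L_4).$$
Decomposing $y_3=y_3'+y_3''$ accordingly, the inclusion $X_1\subset X$ sends a cycle $(y_1,y_2,y_3)$ to $(y_1,y_2+y_3',y_3'')$.

For $j\in J_+$, the class $a_{2j}$ lies in the summand $\Sigma(\mathcal L)$ of the cover of the equator. It is therefore torsion modulo $L_1+L_3$, and so orthogonal to $L_1\cap L_3$. This gives
$$L_1\cap L_3\subset L_4.\tag{9}$$

Choose markings $\Lambda_1,\Lambda_2,\Lambda_4$ representing $K$. There is a unique marking $\Lambda_3$ meeting $\Lambda_2$ and $\Lambda_4$, and by (9) it also meets $\Lambda_1$. The marked triple $(1,2,3)$ represents $K|_{X_1}$. By Lemma 11, the marked triple obtained from $(F',K')$ is the same, up to a lattice translation. It therefore suffices to show that $\Delta_{123}$ determines $w(F,K,\mathcal C)$.

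Work over the subspace $P\subset\mathfrak h^4$ on which the translates of $\Lambda_i$ and $\Lambda_{i+1}$ meet for $i=1,2,3$. It surjects onto the parameter spaces of the triples $(1,2,3)$, $(2,3,4)$, and $(1,2,4)$. Let $N_{ij}$ be the locus where the translates of $\Lambda_i$ and $\Lambda_j$ meet. Then $N_{24}=P$, and $N_{14}\subset N_{13}$ by (9). Coassociativity gives
$$(1\otimes\Delta_{234})\circ\Delta_{124}=\pm(\Delta_{123}\otimes1)\circ\Delta_{134}.\tag{10}$$

The triple $(T_2,T_3,T_4)$ is a bridge trisection with $b_2=0$. By Proposition 12, $\Delta_{234}$ is an isomorphism. The class $\Delta_{124}$ lies in $R^1(N_{14},\gamma_{124})$.

By (8), the function $\gamma_{123}$ equals $(K_p|_{X_1})^2/8$ plus a constant. The proof that $j=b^+$ in Proposition 12 used only that the pairs are simple. Hence $\Delta_{123}\in R^1(N_{13},\gamma_{123})$. Comparing degrees in (10), and applying (2) inside $N_{13}$, we find
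$$\Delta_{134}\in R^0(N_{14},\gamma_{124}-\gamma_{123}).$$

This element is nonzero, because $\Delta_{124}\neq0$. By Lemma 5(a), we have $\gamma_{124}\le\gamma_{123}+\varepsilon$ on $N_{14}$ for some error $\varepsilon$. In particular, $\gamma_{123}(0)>0$, so $\Delta_{123}$ is a triple as in Lemma 5(c).

Moreover, $\Delta_{134}$ is a nonzero integer multiple of the Gysin map for $N_{14}\subset N_{13}$, composed with a restriction map. Gysin maps compose and commute with tensor products. So (10) says that $\Delta_{124}$ is a nonzero multiple of the restriction of $\Delta_{123}$.

This restriction matches the two origins. It also matches corresponding cones, since $K_p\mapsto K_p|_{X_1}$ is the projection along a negative definite subspace. The ratio in Definition 13 is therefore the same for $\Delta_{124}$ and $\Delta_{123}$. ∎

Take $\mathcal L$ to be the unknot, and replace a trivial disk by a boundary sum of $r$ Möbius bands. Writing $F^r$ for the result and $e_i$ for the exceptional classes, we obtain the blow-up formula
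$$w\Bigl(F^r,K+\sum k_ie_i,\mathcal C\Bigr)=w(F,K,\mathcal C).\tag{11}$$
Since the $k_i$ are odd, the right side is defined whenever the left side is.

### 5.2 The Standard Surfaces

*Proof of Theorem 3.* By (11), it suffices to treat $U_0$. This surface has a bridge trisection with $g=1$. After a braid, we may assume that $T_2=T_*$, $T_3=T_\emptyset$, and $T_1=\sigma_1^{\mp1}T_*$. After a translation and shifts, the objects are
$$A_1=E(\pm\varphi),\qquad A_2=E(0),\qquad A_3=E(0)_{\{\rho\}},\qquad \rho\in\mathbb Z+\tfrac12 .$$
Translate $A_3$ by $\theta$. Equation (8) gives $K_\theta^2=\pm4(\rho+\theta)^2$, so the upper sign occurs for $U_0$.

Over this line of parameters, $I_{13}=E(\varphi(\rho+\theta))$, $I_{12}=E(0)[1]$, and $I_{23}=E(0)$. These equalities hold in $\mathsf T$. Thus $\Delta$ comes from a class in
$$H^1\bigl(\mathbb R,\{\varphi(\rho+\theta)>0\}\bigr)=H^1\bigl(\mathbb R,\{|\rho+\theta|>\tfrac12\}\bigr).$$
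If $K^2>1$, then $\theta=0$ lies in one of these two half-lines. Along that half-line, $K_\theta$ stays in the cone containing $K$. So $s_0$ equals the entry of that cone, which proves the theorem. ∎

## 6 Exotic Unknotted Surfaces

### 6.1 The Surfaces $F_{p,q}$

Choose two real nodal cubics whose nodes have real branches, and which meet transversely in nine real points. For example, perturb two generic real triangles as in $xyz+\epsilon(x^3+y^3)=0$. Blow up the nine points, with exceptional curves $E_i$. The cubics become disjoint, and both have class $f=3h-\sum E_i$.

Blow up the node of the first cubic. Then blow up $p-2$ more times, each time at an intersection point of the cubic with the latest exceptional curve. This produces a chain of real spheres with classes
$$f-2e_1-e_2-\dots-e_{p-1},\quad e_1-e_2,\quad\dots,\quad e_{p-2}-e_{p-1}.$$
Its neighborhood $C_p$ is negative definite, and is bounded by a lens space of order $p^2$ [FS97]. Construct $C_q$ from the second cubic in the same way, with exceptional classes $e'_j$. Call the resulting rational surface $Y$.

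The quotient of $Y$ by conjugation is $S^4$, and the branch locus is $U_{p+q+7}$. The quotient of $C_p$ is a ball. It meets the branch locus in a pushed-in plumbing of bands, bounded by a two-bridge knot. This knot bounds a ribbon disk, whose branched double-cover is a rational homology ball $B_p$. For these facts see [Fin09, Section 3] and [M+23, Section 2].

Let $F_{p,q}$ be obtained by replacing both plumbings by these ribbon disks. If $Z$ is the complement of $C_p\cup C_q$ in $Y$, then $X=\Sigma(F_{p,q})=Z\cup B_p\cup B_q$. It has $b_2=10$ and $\sigma=-8$.

**Lemma 15.** *The manifolds $Z$, $Z\cup C_q$, $Z\cup B_p$, and $X$ are simply connected.*

*Proof.* Since $Y$ is simply connected, $\pi_1(Z)$ is normally generated by the meridians of the first spheres in the two chains. Their orders divide $p^2$ and $q^2$. The sphere $E_1$ meets each of these spheres once and misses the others. So the two meridians are conjugate up to inversion, and both are trivial. Each of the remaining pieces covers a ball along a ribbon surface, and is therefore attached without 1-handles. ∎

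### 6.2 Computation of the Invariant

Let $M=H_2(Z)$, and let $h_0\in M\otimes\mathbb Q$ be the orthogonal projection of $h$. Then $h_0^2\ge1$. Let $\mathcal C$ be the cone containing $h_0$, and put $f_0=f/pq$ and $d=pq-p-q>0$.

**Proposition 16.** *The class $f_0$ is an integral characteristic class on $X$, and*
$$w(F_{p,q},-df_0,\mathcal C)=1,\qquad w(F_{p,q},df_0,\mathcal C)=0 .$$
*There is a constant $C$ such that $w(F_{p,q},K,\mathcal C)$ equals $1$ if $K\cdot h_0>C$, and equals $0$ if $K\cdot h_0<-C$.*

*Proof.* By Lemma 15, $M^*/M\cong H_1(\partial Z)$ is cyclic of order $p^2q^2$. The unimodular lattice $H_2(X)$ corresponds to its unique subgroup of order $pq$. The classes $e_i$ project to $f/p$, and the $e'_j$ project to $f/q$. Hence $f_0\in M^*$. Since $f$ is primitive, $f_0$ has order $pq$ modulo $M$. Therefore $H_2(X)=M+\mathbb Zf_0$.

Every odd integer $k$ can be written uniquely as $k=tpq+aq+bp$, where $t$ is odd, $a$ and $b$ are even, $|a|<p$, and $|b|<q$. Choose a class
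$$K_k=tf+\sum\pm e_i+\sum\pm e'_j$$
whose two sets of signs add up to $a$ and $b$. It is characteristic on $Y$ and projects to $kf_0$. It follows that $kf_0$ is characteristic on $M$, and hence on $M+\mathbb Zf_0$.

Every characteristic class on $X$ now has the form $K=kf_0+2m$ with $k$ odd and $m\in M$. Put $\widetilde K=K_k+2m$. This class has the same restriction to $Z$ as $K$. Its components in the two chains have squares $-(p-1)$ and $-(q-1)$, and range over a finite set.

Consequently, the square minus the signature is the same for $\widetilde K$, for $K$, and for the intermediate characteristic class on $Z\cup B_p\cup C_q$. By Lemma 15, we can apply Theorem 2 twice. Together with Theorem 3, this gives
$$w(F_{p,q},K,\mathcal C)=\begin{cases}1&\text{if }\widetilde K\cdot h>0,\\0&\text{otherwise.}\end{cases}$$
The difference $\widetilde K\cdot h-K\cdot h_0$ is bounded, which proves the last assertion.

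For $k=\mp d$, we have $(t,a,b)=\pm(1,1-p,1-q)$. Since $K_k\cdot h=3t$, the two stated values follow. ∎

*Proof of Theorem 4.* Since $H_1(X;\mathbb Z/2)=0$, the surface $F_{p,q}$ is connected. Summing with a standard projective plane kills the square of a meridian in the group of the complement. The resulting group contains $\pi_1(X)=1$ with index two. Hence the complement of $F^r_{p,q}$ has fundamental group $\mathbb Z/2$.

By [COP23, Theorem A], a surface with this group, nonorientable genus $n$, and normal Euler number different from $\pm2n$ is topologically unknotted. Here the genus is $10+r$ and the normal Euler number is $-2\sigma=16+2r$. So $F^r_{p,q}$ is topologically isotopic to $U_{9+r}$.

For a Lorentzian surface $F$, consider the positive integers $n$ for which
$$w(F,K,\mathcal C)=1\quad\text{and}\quad w(F,K+2nv,\mathcal C)=0$$
for some $K$ and some nonzero integral class $v$ in the closure of $\mathcal C$. Let $D(F)$ be their supremum, or $0$ if there are none. By Theorem 1, $D(F)$ is independent of $\mathcal C$ and is a smooth isotopy invariant. Theorem 3 gives $D(U_{9+r})=0$.

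By Proposition 16 and (11), we have $D(F^r_{p,q})\ge pq-p-q$. The same results show that $2n\,v\cdot h_0\le2C$ for all $n$ and $v$ as above. Since $h_0$ is a rational class in the open cone, $v\cdot h_0$ is bounded below by a positive constant. Thus
$$0<pq-p-q\le D(F^r_{p,q})<\infty .$$
So $D$ is nonzero on each of these surfaces, and takes infinitely many values on them. ∎

**Remark 17.** The invariant also detects the surface of nonorientable genus five from [M+23]. That surface is obtained from $U_{22}$ by blowing down two chains with simply connected complement. The class $K=3h-\sum e_i$ descends to a class $\widehat K$ of square $5$. The authors exhibit a class $\alpha$ of nonnegative square, orthogonal to the chains, with $\alpha\cdot h>0>\alpha\cdot K$. Hence $\widehat K\in-\mathcal C$, while Theorems 2 and 3 give $w=1$ at $(\widehat K,\mathcal C)$. By Theorem 3, this cannot happen for a standard surface.

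## 7 Further Remarks

### 7.1 Odd Khovanov Homology

The group $H_{\mathbb Z}/(L(T)+L(T'))$ is the reduced coloring module of the link $T\cup\overline{T'}$. In it, $a_j$ is the class of an arc, which acts in [MW26] by a difference of two dot maps. In our construction, the same class generates the translations $e^{s\ell_j}$.

If $F$ is a 2-knot, the markings of a bridge trisection, modulo lattice translations, form a torsor over $H^2(\Sigma(F))$. By Proposition 12, each of them has $\Delta=\pm1\in R^0$. The sum of the absolute values is thus $|H_1(\Sigma(F))|$, which is the odd invariant $n(F)$. In this sense, $n(F)$ is the degree zero case of $\Delta$, and $w$ is the degree one case. We do not claim that $w$ can be computed from the odd Khovanov complex itself.

### 7.2 Seiberg–Witten Theory

Theorems 1 through 3 have the same form as familiar properties of the Seiberg–Witten invariants of $\Sigma(F)$. We have not proved that the two invariants agree. We also do not know whether $w$ depends only on $\Sigma(F)$, since the construction uses the covering involution in an essential way.

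## References

[Bir76] J. Birman. On the stable equivalence of plat representations of knots and links. *Canad. J. Math.* 28 (1976).

[COP23] A. Conway, P. Orson, and M. Powell. Unknotting nonorientable surfaces. arXiv:2306.12305.

[Dae15] A. Daemi. Abelian gauge theory, knots and odd Khovanov homology. arXiv:1508.07650.

[Fin09] S. Finashin. Exotic embeddings of $\#6\mathbb{RP}^2$ in the 4-sphere. *Proc. Gökova Geometry-Topology Conference 2008* (2009).

[FKSZ18] P. Feller, M. Klug, T. Schirmer, and D. Zemke. Calculating the homology and intersection form of a 4-manifold from a trisection diagram. arXiv:1711.04762.

[FKV88] S. Finashin, M. Kreck, and O. Viro. Non-diffeomorphic but homeomorphic knottings of surfaces in the 4-sphere. *Lecture Notes in Math.* 1346 (1988).

[FM19] V. Florens and D. Moussard. Torsions and intersection forms of 4-manifolds from trisection diagrams. arXiv:1901.04734.

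[FS97] R. Fintushel and R. Stern. Rational blowdowns of smooth 4-manifolds. *J. Differential Geom.* 46 (1997).

[Hil75] H. Hilden. Generators for two groups related to the braid group. *Pacific J. Math.* 59 (1975).

[HS24] K. Hayden and I. Sundberg. Khovanov homology and exotic surfaces in the 4-ball. *J. Reine Angew. Math.* 809 (2024).

[KhS02] M. Khovanov and P. Seidel. Quivers, Floer cohomology, and braid group actions. *J. Amer. Math. Soc.* 15 (2002).

[KS90] M. Kashiwara and P. Schapira. *Sheaves on Manifolds.* Springer, 1990.

[KSS82] A. Kawauchi, T. Shibuya, and S. Suzuki. Descriptions on surfaces in four-space I: Normal forms. *Math. Sem. Notes Kobe Univ.* 10 (1982).

[LP12] Y. Lekili and T. Perutz. Arithmetic mirror symmetry for the 2-torus. arXiv:1211.4632.

[LS22] R. Lipshitz and S. Sarkar. A mixed invariant of nonorientable surfaces in equivariant Khovanov homology. *Trans. Amer. Math. Soc.* 375 (2022).

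[M+23] G. Matić, F. Öztürk, J. Reyes, A. Stipsicz, and G. Urzúa. An exotic $5\mathbb{RP}^2$ in the 4-sphere. arXiv:2312.03617.

[Miy23] J. Miyazawa. A gauge theoretic invariant of embedded surfaces in 4-manifolds and exotic $P^2$-knots. Preprint, 2023.

[MW26] J. Migdail and S. Wehrli. A module structure on odd Khovanov homology and the odd invariant for ribbon 2-knots. arXiv:2607.04018.

[MZ17] J. Meier and A. Zupan. Bridge trisections of knotted surfaces in $S^4$. *Trans. Amer. Math. Soc.* 369 (2017).

[Ném08] A. Némethi. Lattice cohomology of normal surface singularities. *Publ. Res. Inst. Math. Sci.* 44 (2008).

[OAI26] OpenAI. Exotic four-spheres detected by Khovanov homology. Preprint, December 2026.

[ORS13] P. Ozsváth, J. Rasmussen, and Z. Szabó. Odd Khovanov homology. *Algebr. Geom. Topol.* 13 (2013).

[Ras05] J. Rasmussen. Khovanov's invariant for closed surfaces. Preprint, 2005.

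[RW24] Q. Ren and M. Willis. Khovanov homology and exotic 4-manifolds. arXiv:2402.10452.

[Sal18] A. Saltz. Invariants of knotted surfaces from link homology and bridge trisections. arXiv:1809.06327.

[SVZ26] D. Spyropoulos, R. S. Vidyarthi, and C. Zhang. Plane Floer homology and the odd Khovanov homology of 2-knots. arXiv:2603.22033.

[Tam08] D. Tamarkin. Microlocal condition for non-displaceability. arXiv:0809.1584.

[Tan06] K. Tanaka. Khovanov–Jacobsson numbers and invariants of surface-knots derived from Bar-Natan's theory. *Proc. Amer. Math. Soc.* 134 (2006).
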